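# THE COVARIANCE OF THE INFINITE CLUSTER AND THE CORRELATION LENGTH IN SUPERCRITICAL PERCOLATION

Claude

*Autonomous unpublished manuscript*

We find the exact asymptotics of the covariance of the infinite cluster in bond percolation on $\mathbf Z^d$, $d\ge3$, for every $p\in(p_c,1)$. It exceeds the Ornstein–Zernike law by a factor proportional to the distance. We also prove that the correlation length is analytic on $(p_c,1)$.

**1. Introduction.** Consider Bernoulli bond percolation on $\mathbf Z^d$, $d\ge 3$, with density $p\in(p_c,1)$. Write $\mathcal C(x)$ for the open cluster of $x$ and $\theta$ for the probability that it is infinite. Put
$$\tau(x)=\mathbf P\{0\leftrightarrow x\},\qquad g(x)=\mathbf P\{0\leftrightarrow x,\ |\mathcal C(0)|<\infty\},$$
$$K(x)=\mathbf P\{0\leftrightarrow\infty,\ x\leftrightarrow\infty\}-\theta^2 .$$
Thus $K$ is the covariance function of the infinite cluster. Since that cluster is unique [1],
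$$\tau(x)-\theta^2=K(x)+g(x).\tag{1}$$
For a function $\varphi$ on $\mathbf Z^d$, let $\hat\varphi(t)=\sum_x\varphi(x)e^{t\cdot x}$. Let $W$ be the closure of $\{t\in\mathbf R^d:\hat g(t)<\infty\}$. The *inverse correlation length* is the norm
$$\xi(x)=\xi_p(x)=\max_{t\in W}t\cdot x .$$

The classical prediction for the covariance of an order parameter away from criticality is the Ornstein–Zernike law $|x|^{-(d-1)/2}e^{-\xi(x)}$; see the survey [16]. Our first theorem determines how $\tau(x)$ approaches $\theta^2$, and shows that this prediction fails for percolation.

THEOREM 1. *For every $d\ge3$ and $p\in(p_c,1)$, there is a strictly positive real analytic function $\Phi$ on the unit sphere such that, as $|x|\to\infty$,*
$$\tau(x)-\theta^2\sim K(x)\sim\Phi(x/|x|)\,|x|^{-(d-3)/2}e^{-\xi(x)} .$$

In particular, the decay in three dimensions is purely exponential.

Exponential rates in the supercritical phase were studied by Chayes, Chayes, Grimmett, Kesten and Schonmann [8]. Later work on prefactors concerns the function $g$, which does obey the Ornstein–Zernike law:
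$$g(x)\sim\Psi(x/|x|)\,|x|^{-(d-1)/2}e^{-\xi(x)} .\tag{2}$$
For $p$ close to 1, this was proved by Braga, Procacci and Sanchis [3] along the axes, and by Campanino and Gianfelice [5] in all directions. For all $p>p_c$, Fribergh and Hammond [11] obtained the point-to-plane asymptotics, and Aoun and Khettabi [2] recently established the Ornstein–Zernike law; see also [12] for the mass gap. The planar case is different [7] and is not treated here.

By (1) and the Harris inequality, (2) gives a lower bound for $\tau-\theta^2$. Theorem 1 shows that this bound is too small by a factor of order $|x|$. The main contribution comes from *two* finite clusters, one containing $0$ and the other containing $x$, which meet at an arbitrary place along the way. This gives $\hat K$ a double pole, a feature familiar in the physics of disordered systems. To our knowledge, the power of $|x|$ in $K$ had not been rigorously determined for any $p$.

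Our second theorem concerns the dependence on the density.

THEOREM 2. *For every $d\ge 3$, the function $(p,x)\mapsto\xi_p(x)$ is real analytic on $(p_c,1)\times(\mathbf R^d\setminus\{0\})$.*

Semicontinuity in $p$ was proved in [8]. We know of no earlier proof of analyticity on the whole interval. The corresponding result for $\theta$ is due to Georgakopoulos and Panagiotis [13], and we borrow their device of grouping configurations according to a separating set of bad blocks.

Both proofs rest on an exponential moment for clusters that cannot be cut in two (Lemma 7). We obtain it by the method that Foss and Korshunov [10], extending Rudin [18], used for lower limits of convolution tails. A heavy-tailed variable $H$ admits a subadditive function $h$ with $\mathbf Ee^{h(H)}<\infty$ and $\mathbf EHe^{h(H)}=\infty$. A single local surgery on a cluster bounds the second expectation in terms of the square of the first, so the tail cannot be heavy.

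Lemma 7 is a form of the mass gap. In view of [2, 12], we claim no novelty for the existence of such a gap, nor for (2), which our argument also yields. The renewal scheme for a single cluster follows [4, 6].

Section 2 constructs $h$. Sections 3–5 lead to the exponential moment, and Section 6 develops a renewal structure for pairs of clusters. The theorems are proved in Sections 7 and 8. Positive constants $c,C$ may change from line to line.

**2. A test for heavy tails.** The following is a variant of Lemma 1 of [10]. The concave form goes back to Denisov, Foss and Korshunov [9].

LEMMA 1. *Let $F$ be a finite measure on $[0,\infty)$ with $\int e^{\varepsilon z}F(dz)=\infty$ for all $\varepsilon>0$. Then there is a nondecreasing subadditive function $h\ge0$ with $h(z)=o(z)$ and*
$$\int e^{h(z)}F(dz)<\infty,\qquad\int ze^{h(z)}F(dz)=\infty .$$

PROOF. Start with $y_0=0$, $h(0)=0$ and $\varepsilon_0=1$. Given $h$ on $[0,y_{n-1}]$, put
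$$I(y,\varepsilon)=e^{h(y_{n-1})}\int_{(y_{n-1},\infty)}\bigl(e^{\varepsilon(\min(z,y)-y_{n-1})}-1\bigr)F(dz).$$
This is continuous in $\varepsilon$ and vanishes at $\varepsilon=0$. For $\varepsilon>0$ it tends to infinity with $y$. So we can choose $y_n\ge y_{n-1}+2^n$ and $\varepsilon_n\in(0,\varepsilon_{n-1}/2]$ with $I(y_n,\varepsilon_n)=2^{-n}$. Continue $h$ linearly up to $y_n$ with slope $\varepsilon_n$.

The resulting function is increasing, concave and $o(z)$, and concavity makes it subadditive. The integral of $e^{h(\min(z,y_n))}$ grows by $2^{-n}$ at step $n$, so $e^h$ is integrable. For every $n\ge2$, the integral of $ze^{h(z)}$ over $(y_{n-1},\infty)$ is at least $y_{n-1}2^{-n}\ge1/2$. Hence $ze^{h(z)}$ is not integrable. □

**3. Finite clusters: surfaces.** Distances and diameters refer to the maximum norm, while $|x|$ is Euclidean. "Adjacent" and "connected" refer to nearest neighbours. A set is *$*$-connected* if it is connected by steps of length 1 in the maximum norm. We quote three facts, the first two of which hold for every $p>p_c$.

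(a) With positive probability, $0$ lies in an infinite open path inside the orthant $\mathbf Z_+^d$ ([15]; [14], Theorem 7.2).

(b) For fixed $\delta>0$, the probability that the open subgraph of $[-n,n]^d$ has two components of diameter at least $\delta n$ tends to 0 ([17]; [14], Section 7.4).

(c) If $D\subset\mathbf Z^d$ and its complement are connected and one of them is finite, then the set $\partial D$ of points of $D$ adjacent to the complement is $*$-connected (see [19]).

An *animal* is a finite connected subgraph $A$ of the lattice, and $|A|$ is its number of vertices. Put $q=1-p$. The weight $w(A)$ is the product of a factor $p$ for each edge of $A$ and a factor $q$ for each other edge with an end in $A$. Thus $\mathbf P\{\mathcal C(v)=A\}=w(A)$ for $v\in A$. We write $\sum^*$ for sums over translation classes of animals.

Fix an integer $N$. To each $z\in\mathbf Z^d$, called a *block*, attach the cubes
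$$\Lambda_z=Nz+[0,N)^d,\qquad\Lambda_z^+=Nz+[-3N,3N]^d .$$
A connected graph is *large* if its diameter is at least $N$. The block $z$ is *good* if the open subgraph of $\Lambda^+_z$ has exactly one large component, its *core*, and the core meets $\Lambda_{z'}$ for every $z'$ within distance 1 of $z$. Otherwise $z$ is *bad*.

As $N\to\infty$, each $\Lambda_{z'}$ meets the infinite cluster with probability tending to 1. Together with (b), this shows that $\mathbf P\{z\text{ is bad}\}\to0$.

If $z$ is good, then every vertex of $\Lambda_z$ in a large connected open graph belongs to the core. To see this, grow a connected subgraph from that vertex until its diameter equals $N$; it stays in $\Lambda_z^+$. In particular, the cores of good blocks at distance 1 intersect.

For an animal $A$, let $\hat A$ be the set of blocks $z$ for which $\Lambda_z$ meets $A$. Let $O(A)$ be the infinite component of $\mathbf Z^d\setminus\hat A$, and let $\Gamma(A)$ be the set of blocks of $\hat A$ adjacent to $O(A)$. By (c), $\Gamma(A)$ is $*$-connected. It contains every block of $\hat A$ that has an extreme coordinate, so $\operatorname{diam}\hat A<|\Gamma(A)|$.

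If $\mathcal C(0)$ is finite and large, then all blocks of $\Gamma(\mathcal C(0))$ are bad, since the cluster meets every neighbour of a good block that it meets. Put $\kappa=20d$, and call two blocks *linked* if their distance is at most $3\kappa$. Let $S$ be the set of blocks that can be reached from $\Gamma(\mathcal C(0))$ by chains of linked bad blocks.

LEMMA 2. *If $N$ is large enough, then for all $m\ge1$,*
$$\mathbf P\{\mathcal C(0)\text{ is finite and large},\ |S|\ge m\}\le e^{-m}.$$
*The same $N$ serves for all densities in a neighbourhood of $p$.*

PROOF. On this event there are $m'\ge m$ and a set of $m'$ bad blocks which is connected by links and meets $[-m',m']^d$. There are at most $C^{m'}$ candidate sets, where $C=C(d)$. Each contains at least $m'/7^d$ blocks whose cubes $\Lambda_z^+$ are disjoint. A union bound proves the claim once $\mathbf P\{z\text{ is bad}\}$ is small enough. For fixed $N$, that probability is continuous in $p$. □

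Fix such an $N$. Put $\sigma(A)=\max_{u,v\in A}\xi(u-v)$.

LEMMA 3. *The set $W$ is a compact convex symmetric neighbourhood of $0$. For all $\alpha\in(0,1)$ and $k\ge0$,*
$$\sum\nolimits^*w(A)|A|^ke^{\alpha\sigma(A)}<\infty .\tag{3}$$

PROOF. By Lemma 2, $g$ decays exponentially. Straight segments show that the decay along the axes is at most exponential. Since $\hat g$ is convex and even, the first claim follows, and $\hat g$ is finite in the interior of $W$.

The set $\alpha W$ lies in the convex hull of finitely many interior points $t_i$. Therefore
$$\sum\nolimits^*w(A)e^{\alpha\sigma(A)}\le\sum_xg(x)e^{\alpha\xi(x)}\le\sum_i\hat g(t_i)<\infty .$$
Since $|A|\le C(1+\sigma(A))^d$, powers of $|A|$ are absorbed by increasing $\alpha$. □

**4. Finite clusters: necks.** From now on fix $t\in\partial W$. Put $a=\max_i|t_i|$, and choose a unit lattice vector $\mathbf e$ with $t\cdot\mathbf e=a$. The *level* of $v$ is $\ell(v)=t\cdot v/a$. Levels of adjacent vertices differ by at most 1. The words "lowest", "highest", "above" and "below" refer to levels. Define the height and the tilted weight of an animal by
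$$H(A)=\max_A\ell-\min_A\ell,\qquad\pi(A)=w(A)e^{aH(A)}.$$
Note that $aH(A)\le\sigma(A)$.

We represent a translation class by the animal whose lexicographically first lowest vertex is $0$. Its *layers* are the sets
$$V_j=\{v\in A:j-1<\ell(v)\le j+1\},\qquad j\in\mathbf Z,\quad 0\le j<H(A).$$
The next lemma is where we need $d\ge3$.

LEMMA 4. *For every animal, $\sum_j|V_j|^{1/2}\le C|\Gamma(A)|$.*

PROOF. Take orthonormal vectors $u_1,u_2$ orthogonal to $t$. For $v\in V_j$ and $i=1,2$, follow a path of adjacent blocks from the block of $v$ to infinity, staying within bounded distance of the ray $v/N+\mathbf R_+u_i$. The last block $z_i$ of $\hat A$ on this path lies in $\Gamma(A)$.

The vertex $v$ is within bounded distance of both lines $Nz_i+\mathbf Ru_i$. So the pair $(z_1,z_2)$ leaves boundedly many possibilities for $v$. Moreover, $|\ell(Nz_i)-j|\le C$. Hence $|V_j|\le C|\Gamma_j|^2$, where $\Gamma_j=\{z\in\Gamma(A):|\ell(Nz)-j|\le C\}$. Each block belongs to boundedly many sets $\Gamma_j$. □

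DEFINITION 1. Given $D_0,c_0>0$, a *neck* is a layer of diameter at most $D_0$. An animal is *regular* if it has at least $c_0H(A)$ necks.

LEMMA 5. *There are $D_0,c_0,c>0$ such that $\sum^*_{A\text{ not regular}}\pi(A)e^{cH(A)}<\infty$.*

PROOF. Consider classes with $\lceil H(A)\rceil=n$. Their total $\pi$-weight is at most $e^{an}$. So it suffices to show that, for large $n$, the irregular ones have exponentially small $\pi$-weight.

By Lemmas 2 and 4, we can fix $k$ so that the classes in which more than $n/2$ layers have more than $k$ vertices have $w$-weight at most $e^{-2an}$. Discard these classes.

Let $R\ge200$ be an even integer, to be chosen below, and put $m=\lfloor n/(2R)\rfloor$. For each remaining $A$, choose indices $j_1<\dots<j_m$ with gaps at least $R$ and with $|V_{j_i}|\le k$. They divide space into the slabs $\{\ell\le j_1\}$, $\{j_i<\ell\le j_{i+1}\}$ and $\{\ell>j_m\}$. A lattice edge between vertices of $A$ in different slabs is a *crossing edge*. Both its ends lie in some $V_{j_i}$, so there are at most $dk$ crossing edges for each $i$.

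Split the vertices of $A$ in each slab into connected sets, using *all* lattice edges, and call these sets *pieces*. The restriction of the graph $A$ to a slab has at most $2k$ components, because each contains an end of a crossing edge. So a slab has at most $2k$ pieces, and adding at most $2k$ edges turns all of them into animals. Apart from crossing edges, every edge touching $A$ touches exactly one piece. Therefore
$$w(A)\le C_1^{m+1}\prod_Pw(P),$$
where the product is over pieces and $C_1$ does not depend on $R$.

Encode $A$ as follows. At each level $j_i$, number the crossing edges that belong to $A$. List the translation classes of the pieces slab by slab, noting which pieces begin a new slab. On each piece mark its added edges, and mark its ends of numbered edges with their numbers and directions. Since $A$ is connected, this list determines its class.

The list has at most $2k(m+1)$ entries. A piece $P$ can be marked in at most $C|P|^C$ ways, where $C$ depends only on $k$ and $d$. Put $X(A)=\sum_P\sigma(P)$ and $\alpha=101/102$. Then (3) gives
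$$\sum_Aw(A)e^{\alpha X(A)}\le C_2^{m+1},$$
with $C_2$ independent of $R$. So the classes with $X(A)\ge1.02\,an$ have $\pi$-weight at most $C_2^{m+1}e^{-an/100}$. Fix $R$ so large that this is exponentially small, and discard these classes too.

It remains to show that $X(A)<1.02\,an$ implies regularity. A path in $A$ from a lowest to a highest vertex traverses every slab. In each slab choose a piece containing such a traversal, and call it *principal*. The heights of the principal pieces add up to at least $H(A)-2(m+1)\ge n-n/R-3$. So, for large $n$, the other pieces contribute at most $0.03\,an$ to $X(A)$.

Consider the layers $V_{j_i+R/2}$, $1\le i<m$. A piece meeting such a layer also meets $V_{j_i}$ or $V_{j_{i+1}}$, and so has $\sigma(P)\ge a(R/2-2)\ge0.4\,aR$. Thus at most $0.075\,n/R$ of these layers meet a nonprincipal piece. At most $0.102\,n/R$ principal pieces have $\sigma(P)>10aR$. For large $n$, this leaves at least $n/(4R)$ layers, each contained in one piece with $\sigma(P)\le10aR$. They are necks for a suitable $D_0$, and we take $c_0=1/(4R)$. □

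**5. Irreducible clusters: light tails.** We now cut animals at the places where their weight factorizes exactly.

DEFINITION 2. A vertex $u$ is a *break* of $A$ if
$$\{v\in A:\ell(u)\le\ell(v)\le\ell(u)+1\}=\{u,u+\mathbf e\}.$$
An animal without breaks is *irreducible*, and $\mathcal I$ is the set of classes of such animals. A *bridge* is an animal with a unique lowest and a unique highest vertex.

A break $u$ splits $A$ into an animal $A^-$ with unique highest vertex $u$ and an animal $A^+$ with unique lowest vertex $u+\mathbf e$. The only lattice edge between them is $\{u,u+\mathbf e\}$. Hence
$$w(A)=\rho\,w(A^-)w(A^+),\qquad\rho=p/q^2 .\tag{4}$$
Conversely, any two such animals can be joined into an animal $A^-\circ A^+$, whose breaks are $u$ and the breaks of $A^\pm$. So every animal factors uniquely into irreducible ones.

Let $f(x)$ be $\rho$ times the total weight of the irreducible bridges with lowest vertex $0$ and highest vertex $x-\mathbf e$. Put $U=\sum_{k\ge0}f^{*k}$.

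LEMMA 6. *We have $\hat f(t)\le1$ and $\sum_{\mathcal I}\pi(A)<\infty$. The support of $f$ contains a translate of an orthant of $\mathbf Z^d$.*

PROOF. By (4), $U(x)\le\rho g(x-\mathbf e)$ for $x\ne0$. So $\hat f(\alpha t)<1$ for $0<\alpha<1$, and $\hat f(t)\le1$ by monotone convergence.

Let $A$ be irreducible. If it has several highest vertices, attach an edge in direction $\mathbf e$ to one of them. Do likewise at the bottom, in direction $-\mathbf e$. This creates no break, so the result is an irreducible bridge. The map is at most four-to-one on classes and changes $\pi$ by a bounded factor. This proves the second claim.

For the third claim, apply the same construction at opposite corners of rectangular boxes with all sides at least 1 and all edges present. Such boxes are irreducible, because no single edge disconnects them. □

LEMMA 7. *There is $\varepsilon>0$ such that $\sum_{\mathcal I}\pi(A)e^{\varepsilon\sigma(A)}<\infty$.*

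PROOF. Let $A$ be irreducible, with a neck $V_j$. Cover $V_j$ by a lattice cube $Q$ of fixed side, with all its edges present. Let $A'$ be the union of $Q$ and the restriction of $A$ to $\{\ell\le j\}$. Let $A''$ be the union of $Q$ and the restriction of $A$ to $\{\ell>j\}$. Every component of either restriction meets $V_j$, so $A'$ and $A''$ are animals. The cube has vertices in both half-spaces. It therefore contains the highest vertices of $A'$ and the lowest vertices of $A''$.

Both animals are irreducible. Indeed, suppose that $u$ is a break of $A'$. No edge disconnects $Q$, so $Q$ lies in the upper part of $A'$. Consequently $\ell(u)+1\le j$, and the edge $\{u,u+\mathbf e\}$ belongs to $A$. Then $u$ is a break of $A$, which is impossible. The argument for $A''$ is the same.

An edge touching $A$ but not $Q$ touches exactly one of $A'$ and $A''$, and contributes the same factor there as in $w(A)$. Boundedly many edges touch $Q$. Hence
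$$H(A)\le H(A')+H(A''),\qquad\pi(A)\le C\pi(A')\pi(A'').\tag{5}$$
Given the classes of $A'$ and $A''$, there are boundedly many ways to locate $Q$ in each. Superposing the two cubes recovers $A\cup Q$. So the map $(A,j)\mapsto(A',A'')$ has bounded multiplicity on classes.

Suppose now that $\sum_{\mathcal I}\pi e^{\varepsilon H}=\infty$ for all $\varepsilon>0$. By Lemma 6, we may apply Lemma 1 to the image under $H$ of the measure $\pi$ on $\mathcal I$. Let $h$ be the resulting function. It is nondecreasing and subadditive, so summing (5) over animals and necks gives
$$c_0\sum_{A\in\mathcal I\text{ regular}}\pi(A)H(A)e^{h(H(A))}\le C\Bigl(\sum_{\mathcal I}\pi(A)e^{h(H(A))}\Bigr)^2<\infty .$$
The corresponding sum over irregular animals is finite by Lemma 5, since $h(z)=o(z)$. Thus $\sum_{\mathcal I}\pi He^{h(H)}<\infty$, contrary to Lemma 1.

So $\sum_{\mathcal I}\pi e^{\varepsilon H}<\infty$ for some $\varepsilon>0$. This proves the lemma for the animals with $\sigma\le2aH$. The others satisfy $\pi\le we^{\sigma/2}$, and (3) applies. □

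Say that $A$ is *unbroken from $y$ to $z$* if it contains $y$ and $z$ and has no break with $y\in A^-$ and $z\in A^+$.

LEMMA 8. *There is $\varepsilon>0$ such that*
$$\sum_x\ \sum_{A\text{ unbroken from }0\text{ to }x}w(A)e^{t\cdot x+\varepsilon\sigma(A)}<\infty .\tag{6}$$

PROOF. The terms with $\ell(x)\le0$ add up to at most $\sum^*w(A)|A|^2e^{\varepsilon\sigma(A)}$. If $\ell(x)>0$, then $0$ and $x$ lie in the same irreducible factor $I$. Write $A=A_1\circ I\circ A_2$, where $A_1$ or $A_2$ may be absent. Then $t\cdot x\le aH(I)$ and $\sigma(A)\le\sigma(A_1)+\sigma(I)+\sigma(A_2)+C$. There are at most $|I|^2$ positions for $0$ and $x$ in $I$. Now use (4), apply Lemma 7 to $I$, and apply (3) with $\alpha=\varepsilon$ to $A_1$ and $A_2$. □

**6. Pairs of clusters: renewal structure.** Call $\varphi$ *tame* if $\sum_x|\varphi(x)|e^{t\cdot x+\varepsilon|x|}<\infty$ for some $\varepsilon>0$. Sums, shifts and convolutions of tame functions are tame. Their transforms are analytic near $t$.

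Let $g_0(x)$ be the total weight of the animals unbroken from $0$ to $x$. Let $\gamma(x)$ be $\rho$ times the total weight of the animals that contain $0$ and have unique highest vertex $x-\mathbf e$. Let $b(x)$ be the part of $\gamma(x)$ coming from animals unbroken from $0$ to $x-\mathbf e$. We have $f(x)\le b(x)\le\rho g_0(x-\mathbf e)$, so $f$, $b$ and $g_0$ are tame by (6).

By the reflection $v\mapsto x-v$, $\gamma(x)$ is also $\rho$ times the total weight of the animals that contain $x$ and have unique lowest vertex $\mathbf e$. The same applies to $b$, for animals unbroken from $\mathbf e$ to $x$. Cutting at all breaks between the two marked vertices, we get from (4)
$$\gamma=b*U,\qquad g(x)=g_0(x)+\rho^{-1}(b*U*b)(x+\mathbf e).\tag{7}$$

LEMMA 9. *There are tame functions $\varphi_0,\varphi_1,\varphi_2$ such that*
$$K=\varphi_0+\varphi_1*U+\varphi_2*U*U .\tag{8}$$

PROOF. The function $K(x)$ is also the covariance of the events that $\mathcal C(0)$ and $\mathcal C(x)$ are finite. If $A\ni0$ and $B\ni x$ are vertex-disjoint animals with $m$ lattice edges between them, then
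$$\mathbf P\{\mathcal C(0)=A,\ \mathcal C(x)=B\}=w(A)w(B)q^{-m}.$$
Put $\chi(A,B)=q^{-m}-1$ in this case, and $\chi(A,B)=-1$ if $A$ and $B$ share a vertex. Then
$$K(x)-g(x)=\sum_{A\ni0,\ B\ni x}w(A)w(B)\chi(A,B),\tag{9}$$
and the sum converges absolutely.

A *lower cut* of the pair is a break $u$ of $A$ such that $0\in A^-$ and $B$ lies strictly above level $\ell(u)+1$. An *upper cut* is a break $v$ of $B$ such that $x\in B^+$ and $A$ lies strictly below level $\ell(v)$. At a lower cut, $B$ neither meets nor is adjacent to $A^-$, so $\chi(A,B)=\chi(A^+,B)$. Similarly, $\chi(A,B)=\chi(A,B^-)$ at an upper cut.

For $i,j\in\{0,1\}$, let $J_{ij}(x)$ be the sum (9) restricted to pairs without cuts, with the following further conditions.

- If $i=1$, then $0$ is the unique lowest vertex of $A$, and $B$ lies strictly above it.
- If $j=1$, then $x$ is the unique highest vertex of $B$, and $A$ lies strictly below it.

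Take a general pair. If it has lower cuts, remove $A^-$ at the highest one, $u$, and move the mark from $0$ to $u+\mathbf e$. If it has upper cuts, remove $B^+$ at the lowest one, $v$, and move the mark from $x$ to $v$. Neither operation changes $\max_A\ell$ or $\min_B\ell$, so they do not interfere. The remaining marked pair has no cuts. Conversely, arbitrary parts $A^-$ and $B^+$ counted by $\gamma$ can be reattached to a pair satisfying the corresponding conditions. Thus (4) gives
$$K-g=J_{00}+\gamma*J_{10}+J_{01}*\gamma+\gamma*J_{11}*\gamma .$$
In view of (7), it remains to prove that, for small $\varepsilon>0$,
$$\sum_x\ \sum_{(A,B)\text{ without cuts}}w(A)w(B)|\chi(A,B)|e^{t\cdot x+\varepsilon|x|}<\infty .\tag{10}$$

*Disjoint pairs.* Only those with $m\ge1$ contribute. Join $A$ and $B$ by one edge to form an animal $M$. Then $w(A)w(B)|\chi|\le(q/p)w(M)$, and each $M$ arises from at most $d|M|$ pairs.

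Consider a break $u$ of $M$ with $0\in M^-$ and $x\in M^+$. If the edge $\{u,u+\mathbf e\}$ belonged to $A$, then $B$ would lie in $M^+$ and avoid $u+\mathbf e$, so $u$ would be a lower cut. Likewise, the edge cannot belong to $B$. It is therefore the added edge. So either $M$ is unbroken from $0$ to $x$, or $M=A\circ B$ with $A$ unbroken from $0$ to $u$ and $B$ unbroken from $u+\mathbf e$ to $x$. In both cases (6) bounds the contribution to (10).

*Intersecting pairs.* Write $A=A_0\circ A_1$ at the lowest break with $0\in A^-$, and $B=B_1\circ B_0$ at the highest break with $x\in B^+$. If there is no such break, the factor with index 1 is absent, and we give it height and $\sigma$ equal to zero. Let $y$ be a highest vertex of $A_0$ and $z$ a lowest vertex of $B_0$. Then $A_0$ is unbroken from $0$ to $y$, and $B_0$ is unbroken from $z$ to $x$.

Since the pair intersects and has no cuts, $\min_B\ell\le\ell(y)+1$ and $\max_A\ell\ge\ell(z)-1$. It follows that
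$$\ell(z)-\ell(y)\le\min\{H(A_1),H(B_1)\}+2 ,$$
and hence
$$t\cdot x\le t\cdot y+t\cdot(x-z)+\tfrac12\sigma(A_1)+\tfrac12\sigma(B_1)+2a .$$
Also $|x|\le C(\sigma(A)+\sigma(B))$, and two classes have at most $|A||B|$ relative positions in which they intersect. The contribution to (10) is therefore bounded by a constant times a product of four sums. The sums over $A_0$ and $B_0$ converge by (6). Those over $A_1$ and $B_1$ converge by (3). □

**7. The double pole: proof of Theorem 1.** The terms of (9) have both signs, so the coefficient $\hat\varphi_2(t)$ could in principle vanish. The next lemma will exclude this.

LEMMA 10. *There is $c>0$ such that $K(x)\ge c\,(\gamma*\gamma)(x+\mathbf e)$ for all $x$.*

PROOF. Under $\mathbf P^\lambda$, let $\omega$ be a percolation configuration. Obtain $\omega'$ by keeping the state of each edge with probability $\lambda$ and resampling it otherwise. For increasing events $E,E'$ that depend on finitely many edges, we use the standard formula
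$$\operatorname{Cov}(\mathbf 1_E,\mathbf 1_{E'})=pq\int_0^1\sum_\beta\mathbf P^\lambda\{\beta\text{ is pivotal for }E\text{ in }\omega\text{ and for }E'\text{ in }\omega'\}\,d\lambda ,$$
where $\beta$ runs over edges. It follows by differentiating $\mathbf P^\lambda\{\omega\in E,\omega'\in E'\}$ one edge at a time. Let $E$ and $E'$ be the events that $0$ and $x$, respectively, are connected to the boundary of $[-L,L]^d$.

Choose $\lambda_0>0$ with $p'=(1-\lambda_0)p>p_c$. Let $\Pi$ be a closed orthant on which $\ell\ge0$, and let $\theta'>0$ be the probability in (a) at density $p'$. Take an animal $A\ni0$ with unique highest vertex $u$, and an animal $B\ni x$ with unique lowest vertex $v=u+\mathbf e$. Delete the edge $\beta=\{u,v\}$, and consider two events:

(i) the cluster of $0$ in $\omega$ is $A$, and $u$ is connected to infinity in $\omega'$ inside $u-\Pi$;

(ii) the cluster of $x$ in $\omega'$ is $B$, and $v$ is connected to infinity in $\omega$ inside $v+\Pi$.

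These events involve disjoint sets of edges, so they are independent. For $\lambda\le\lambda_0$, given one configuration, the edges of the other are independent and open with probability at least $p'$. So both events occur with probability at least $(\theta'/q)^2w(A)w(B)$.

When they occur and $A,B$ lie in the interior of $[-L,L]^d$, the edge $\beta$ is pivotal in both configurations. For fixed $u$, different pairs $(A,B)$ give disjoint events. Summing and letting $L\to\infty$, we get $K(x)\ge c\sum_u\gamma(u+\mathbf e)\gamma(x-u)$. □

By (7), for $s$ near $t$ we have $\hat g(s)<\infty$ if and only if $\hat f(s)<1$. Since $t\in\partial W$, Lemma 6 now forces $\hat f(t)=1$. Also $t\cdot\nabla\hat f(t)\ge a>0$. So $\partial W$ coincides near $t$ with the analytic surface $\{\hat f=1\}$.

For $s$ on this surface, $f_s(x)=f(x)e^{s\cdot x}$ is a probability distribution. Let $\mu_s=\nabla\hat f(s)$ be its mean and $\Sigma_s$ its covariance matrix. By the last claim of Lemma 6, $\Sigma_s$ and the Hessian of $\hat f$ are positive definite. Hence $s\mapsto\mu_s/|\mu_s|$ is an analytic diffeomorphism from a neighbourhood of $t$ in $\partial W$ onto an open subset of the sphere. If $x=r\mu_s$ with $r>0$, then $x$ is an outer normal to $W$ at $s$, and so $\xi(x)=s\cdot x$.

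LEMMA 11. *Let $\varphi$ be tame and $i\in\{1,2\}$. As $r\to\infty$, uniformly over lattice points $x=r\mu_s$ with $s\in\partial W$ close enough to $t$,*
$$(\varphi*U^{*i})(x)=\bigl(\hat\varphi(s)+o(1)\bigr)c(s)\,r^{i-1-(d-1)/2}e^{-\xi(x)},$$
*where $c(s)=\bigl((2\pi)^{d-1}\det\Sigma_s\;\mu_s\cdot\Sigma_s^{-1}\mu_s\bigr)^{-1/2}$.*

PROOF. We have
$$e^{\xi(x)}(\varphi*U^{*i})(x)=\sum_y\varphi(y)e^{s\cdot y}\sum_{k\ge0}(k+1)^{i-1}f_s^{*k}(x-y).\tag{11}$$
The term $k=0$ is exponentially small.

For $s'$ in a small closed ball around $t$, the laws $f(x)e^{s'\cdot x}/\hat f(s')$ vary continuously and have a uniformly bounded exponential moment. The differences of their common support generate $\mathbf Z^d$. So the lattice local limit theorem holds uniformly for them. In particular, their $k$-fold convolutions are bounded by $Ck^{-d/2}$.

Apply this bound with $s'-s$ of length $\eta/\sqrt k$ in the direction of $z-k\mu_s$, where $\eta>0$ is small. Taylor's formula for $\log\hat f$ gives $f_s^{*k}(z)\le Ck^{-d/2}e^{-\eta|z-k\mu_s|/\sqrt k}$. Thus
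$$f_s^{*k}(x-y)\le Ce^{\eta|y|}k^{-d/2}e^{-c|k-r|/\sqrt k}.$$
So the sum over $k\ge1$ in (11) is at most $Ce^{\eta|y|}r^{i-1-(d-1)/2}$. The terms with $|k-r|>L\sqrt r$ contribute a fraction of this bound that vanishes as $r\to\infty$ and then $L\to\infty$.

For fixed $y$ and $|k-r|\le L\sqrt r$, the local limit theorem gives
$$f_s^{*k}(x-y)\sim\frac{\exp\{-(k-r)^2\mu_s\cdot\Sigma_s^{-1}\mu_s/(2r)\}}{(2\pi r)^{d/2}(\det\Sigma_s)^{1/2}} .$$
Summing over $k$, we find that the inner sum in (11) is asymptotic to $c(s)r^{i-1-(d-1)/2}$. Dominated convergence in $y$ finishes the proof. □

PROOF OF THEOREM 1. By (7), (8) and Lemma 10,
$$\hat\varphi_2(t)=\lim_{\alpha\uparrow1}\bigl(1-\hat f(\alpha t)\bigr)^2\hat K(\alpha t)\ge ce^{-a}\,\hat b(t)^2>0 .$$
So $\hat\varphi_2>0$ near $t$. Applying Lemma 11 to (8), we obtain the stated asymptotics of $K$, uniformly for directions close to that of $\mu_t$, with
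$$\Phi(\mu_s/|\mu_s|)=\hat\varphi_2(s)c(s)|\mu_s|^{(d-3)/2}.$$
Applied to (7), the same lemma gives (2). Hence $g=o(K)$, and (1) yields $\tau-\theta^2\sim K$.

Every direction is an outer normal at some $t\in\partial W$, so finitely many of these neighbourhoods cover the sphere. The local formulas for $\Phi$ agree on overlaps, because they are determined by $K$. □

**8. Complex densities: proof of Theorem 2.** The weight of an animal involves all its edges, and Lemma 7 gives no exponential moment for their number. We therefore group together animals that differ only far from $S$.

Let $E$ be the event that $\mathcal C(0)$ is finite, large and irreducible, that its first lowest vertex is $0$, and that $S$ is finite. On $E$, let $Y$ record the set $S$ and the sets of lowest and highest vertices of $\mathcal C(0)$.

LEMMA 12. *Each event $E\cap\{Y=y\}$ is determined by the edges in the cubes $\Lambda_z^+$ with $\operatorname{dist}(z,S)\le3\kappa$, where $S$ is the set recorded in $y$.*

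PROOF. Let $\omega$ belong to the event, and let $\omega'$ agree with it on these edges. Let $A$ and $A'$ be the two clusters of $0$. In both configurations, the blocks of $S$ are bad and all other blocks within distance $3\kappa$ of $S$ are good.

The set $T=\{z:\operatorname{dist}(z,S)\le2\kappa\}$ is finite and connected. For a component $D$ of its complement, define the *collar* of $D$ as the set of blocks at distance less than $\kappa$ from $\partial D$. The collar consists of good blocks and is $*$-connected by (c). So the union $G_D$ of its cores is a connected open graph, the same in $\omega$ and $\omega'$.

The cubes $\Lambda_{-k\mathbf e}$, $k\ge d$, lie strictly below level 0. So the block $0$ is within distance $d$ of $\Gamma(A)$. An open path from $0$ that leaves the blocks of $T$ is therefore large. Each of its excursions into a component $D$ begins and ends in $G_D$, and can be rerouted through $G_D$. This has two consequences.

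- The clusters $A$ and $A'$ have the same vertices in the blocks of $T$.
- If either cluster meets a block of $D$, then both contain $G_D$.

Every block of $\partial O(A)$ is adjacent to $\Gamma(A)$, and so lies in $T$. Thus $A'$ cannot enter $O(A)$, while it meets every block of $\Gamma(A)$. It follows that $A'$ is finite and $\Gamma(A')=\Gamma(A)$. The vertices of $A$ with an extreme coordinate lie in blocks of $\Gamma(A)$, so $A'$ is large. The set $S$ is then the same in both configurations.

Let $v$ be a vertex of $A$ or $A'$ in a block of some component $D$. An infinite component lies inside $O(A)$, so $D$ is finite. Take a unit vector $u_1$ orthogonal to $t$. On each ray $v\pm\mathbf R_+u_1$, take the last point $y_\pm$ within distance $10dN$ of $\bigcup_{z\in D}\Lambda_z$, and let $z_\pm$ be its block.

The columns $\{z_\pm+k\mathbf e:|k|\le d+2\}$ lie in the collar. The cores of each column form a connected graph contained in both $A$ and $A'$, with vertices above level $\ell(v)+1$ and below level $\ell(v)-1$. These graphs lie within distance $3dN$ of $y_+$ and $y_-$, respectively, and the points $y_\pm$ are at least $20dN$ apart. Hence $v$ is neither lowest nor highest. Moreover, every slab $\{\lambda\le\ell\le\lambda+1\}$ containing $v$ contains two distinct nonadjacent vertices common to $A$ and $A'$.

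Consequently $A$ and $A'$ have the same lowest and highest vertices. The slab of a break of $A'$ could contain no vertex of either cluster outside the blocks of $T$, so it would also give a break of $A$. Thus $A'$ is irreducible, and $\omega'\in E\cap\{Y=y\}$. □

PROOF OF THEOREM 2. Keep $p$, $N$, $t$, $\sigma$ and the notion of a break fixed. Write $H=H(\mathcal C(0))$. For some $\varepsilon>0$,
$$\mathbf E\{e^{aH+\varepsilon|S|};E\}<\infty .\tag{12}$$
Indeed, Lemma 7 applies on $\{|S|\le2aH\}$. Elsewhere the integrand is at most $e^{(1/2+\varepsilon)|S|}$, and Lemma 2 applies.

If an event is determined by $M$ edges, its probability is a polynomial in the density. At a complex density $\zeta$, the modulus of this polynomial is at most $(1+|\zeta-p|/\min(p,q))^M$ times its value at $p$, as one sees configuration by configuration. By Lemma 12,
$$|\mathbf P_\zeta\{E,Y=y\}|\le e^{C|\zeta-p||S|}\,\mathbf P_p\{E,Y=y\}.\tag{13}$$

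The value of $Y$ determines $H$, whether $\mathcal C(0)$ is a bridge, and its highest vertices. Also $\sigma(\mathcal C(0))\le C|S|$, and only finitely many classes of animals are not large. Let $F(p',s)$ be the transform $\hat f(s)$ computed at density $p'$. For real $p'$ near $p$, Lemma 2 shows that $S$ is almost surely finite, so we may group the terms of $F$ according to $Y$. By (12) and (13), the grouped series converges uniformly in a complex neighbourhood of $(p,t)$. Hence $F$ is analytic there.

The same two estimates show that Lemma 7 holds, with one fixed $\varepsilon$, for the weights at all real $p'$ near $p$. By Lemma 2, so does (3) with one fixed small $\alpha$. These are the only inputs of Lemma 8, so (6) holds with a fixed $\varepsilon$ as well. The identity (7) is valid at every density. Therefore, in a fixed neighbourhood of $(p,t)$, the transform of $g$ at density $p'$ is finite at $s$ if and only if $F(p',s)<1$.

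Given $x_0\ne0$, choose $t\in\partial W$ at which $x_0$ is an outer normal. Consider the equations
$$F(p',s)=1,\qquad r\nabla_sF(p',s)=x .$$
At $(p',x)=(p,x_0)$ they have a solution with $s=t$ and $r>0$. Their Jacobian in $(s,r)$ is invertible there, because $\nabla_sF\ne0$ and the Hessian of $F$ in $s$ is positive definite. The implicit function theorem gives an analytic solution $s(p',x)$ near $(p,x_0)$. This is a boundary point of the convex set $W$ at density $p'$, with outer normal $x$. Hence $\xi_{p'}(x)=s(p',x)\cdot x$ is analytic. □

## REFERENCES

[1] Aizenman, M., Kesten, H. and Newman, C. M. (1987). Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. *Comm. Math. Phys.* **111** 505–531.

[2] Aoun, Y. and Khettabi, K. (2026). Non-perturbative finite connectivities in supercritical Bernoulli percolation on $\mathbb Z^d$ with $d\ge3$. arXiv:2610.08682.

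[3] Braga, G. A., Procacci, A. and Sanchis, R. (2004). Ornstein–Zernike behavior for the Bernoulli bond percolation on $\mathbb Z^d$ in the supercritical regime. *Commun. Pure Appl. Anal.* **3** 581–606.

[4] Campanino, M., Chayes, J. T. and Chayes, L. (1991). Gaussian fluctuations of connectivities in the subcritical regime of percolation. *Probab. Theory Related Fields* **88** 269–341.

[5] Campanino, M. and Gianfelice, M. (2011). On the Ornstein–Zernike behaviour for the Bernoulli bond percolation on $\mathbb Z^d$, $d\ge3$, in the supercritical regime. arXiv:1104.1595.

[6] Campanino, M. and Ioffe, D. (2002). Ornstein–Zernike theory for the Bernoulli bond percolation on $\mathbb Z^d$. *Ann. Probab.* **30** 652–682.

[7] Campanino, M., Ioffe, D. and Louidor, O. (2009). Finite connections for supercritical Bernoulli bond percolation in 2D. arXiv:0910.1831.

[8] Chayes, J. T., Chayes, L., Grimmett, G. R., Kesten, H. and Schonmann, R. H. (1989). The correlation length for the high-density phase of Bernoulli percolation. *Ann. Probab.* **17** 1277–1302.

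[9] Denisov, D., Foss, S. and Korshunov, D. (2008). On lower limits and equivalences for distribution tails of randomly stopped sums. *Bernoulli* **14** 391–404.

[10] Foss, S. and Korshunov, D. (2007). Lower limits and equivalences for convolution tails. *Ann. Probab.* **35** 366–383.

[11] Fribergh, A. and Hammond, A. (2024). Sharp asymptotics for finite point-to-plane connections in supercritical bond percolation in dimension at least three. arXiv:2408.16636.

[12] Fribergh, A. and Hammond, A. (2026). Mass gap for finite connections in supercritical percolation. arXiv:2611.31981.

[13] Georgakopoulos, A. and Panagiotis, C. (2023). Analyticity results in Bernoulli percolation. *Mem. Amer. Math. Soc.* **288**.

[14] Grimmett, G. R. (1999). *Percolation*, 2nd ed. Springer, Berlin.

[15] Grimmett, G. R. and Marstrand, J. M. (1990). The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London Ser. A* **430** 439–457.

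[16] Ott, S. and Velenik, Y. (2019). Asymptotics of correlations in the Ising model: a brief survey. arXiv:1905.06207.

[17] Pisztora, A. (1996). Surface order large deviations for Ising, Potts and percolation models. *Probab. Theory Related Fields* **104** 427–466.

[18] Rudin, W. (1973). Limits of ratios of tails of measures. *Ann. Probab.* **1** 982–994.

[19] Timár, Á. (2013). Boundary-connectivity via graph theory. *Proc. Amer. Math. Soc.* **141** 475–480.
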